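\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\rmQ}{\mathrm{Q}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm-}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{def-}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Iterated abelianization classifies fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that fibered knots are classified by the maximal solvable quotients of derived length eight of their groups, together with meridian and longitude. In the hyperbolic case, six iterations of Beck's abelianization determine the knot quandle.
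\end{abstract}

\section*{Introduction}

The quandle $\rmQ K$ of a knot $K$ determines the knot up to reversed mirror image~\cite{Joyce,Matveev}. For every morphism $\rmQ K\to X$ of quandles, Beck's abelianization produces a linear object from it, an $X$--module $\Omega_X(\rmQ K)$. Szymik~\cite{Szymik} considered the two extreme cases. If $X$ is a point, we get the extended Alexander module, which is a weak invariant. If $X=\rmQ K$, we get the Alexander--Beck module. He proved that it detects the unknot, but it is a module over an object that already knows the knot. This raises the question of how much can be reached by linear steps alone, starting from a point.

\begin{def-}
Let $X_0K$ be the one-point quandle. Inductively, let $X_{j+1}K$ be the image of the universal derivation $\rmQ K\to\Omega_{X_jK}(\rmQ K)$.
\end{def-}

The corresponding tower for the knot group $G$ consists of the quotients $G/G^{(n)}$ by the derived series. Its layers are Cochran's higher-order Alexander modules~\cite{Cochran}. These quotients cannot classify all knots, since they are cyclic whenever the Alexander polynomial is trivial. Groups of fibered knots, on the other hand, are residually solvable. One might therefore hope to distinguish two fibered knots at a depth that depends on their complexity. Our main result, Theorem~\ref{thm:main}, says that one depth works for all of them.

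\begin{thm-}
Two oriented fibered knots, with groups $G$ and $G'$, are isotopic if and only if there is an isomorphism $G/G^{(8)}\cong G'/G'^{(8)}$ that preserves the meridian and the longitude.
\end{thm-}

Here and below, a prime marks a second object, never a commutator subgroup. For hyperbolic knots, no peripheral data are needed. The following combines Theorem~\ref{thm:hyp} and Corollary~\ref{cor:beck}.

\begin{thm-}
Let $K$ be a hyperbolic fibered knot and $K'$ any fibered knot. For $n\geq7$, every isomorphism $G/G^{(n)}\cong G'/G'^{(n)}$ is induced, modulo $G^{(n-1)}$, by a homeomorphism of the exteriors. If $X_6K\cong X_6K'$, then $\rmQ K\cong\rmQ K'$.
\end{thm-}

More generally, a pseudo-Anosov map of any compact oriented surface with boundary is determined up to conjugacy by its outer action on the free solvable group of derived length six (Corollary~\ref{cor:pA}).

The closest earlier result in knot theory points in the opposite direction: Cochran~\cite[Thm.~9.4]{Cochran} showed that non-fibered knots can imitate a non-trivial fibered knot to any given depth. The profinite rigidity theorems of Liu~\cite{Liu} and Xu~\cite{Xu} for hyperbolic $3$--manifolds use all finite quotients, and Koberda~\cite{Koberda} encodes curves on surfaces using an infinite tower of covers. The model for our statements is arithmetic. Sa\"idi and Tamagawa~\cite{ST} recover a number field from a solvable quotient of bounded derived length of its Galois group, and there are similar theorems for curves by Nakamura, Mochizuki, and Yamaguchi, see~\cite{Yamaguchi}. Our methods are unrelated to theirs. We show that simple curves on a surface are unique geodesics in a free solvable group of fixed derived length. We then recover the monodromy by shadowing, an idea that goes back to Franks~\cite{Franks} for abelian covers.

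Section~\ref{sec:flows} recalls the description of free solvable groups by flows, and Section~\ref{sec:simple} applies it to simple curves. In Section~\ref{sec:partners} we transport laminations along an isomorphism of solvable quotients. Sections~\ref{sec:pA} and~\ref{sec:periodic} treat the pseudo-Anosov and the periodic pieces of a monodromy. Section~\ref{sec:knots} contains the proofs of the theorems above.

\section{Free solvable groups}\label{sec:flows}

Let $F$ be the free group on $x_1,\dots,x_r$, and put $\Gamma_k=F/F^{(k)}$, where $F^{(0)}=F$. This group is an iterated extension of free abelian groups, so that it is left-orderable and torsion-free. Let $\mathcal C_k$ be its Cayley graph.

A word defines a path in $\mathcal C_k$ that starts at $1$. The corresponding cellular $1$--chain is its {\em flow}. Since $\pi_1\mathcal C_k=F^{(k)}$, two words have the same flow if and only if they agree in $\Gamma_{k+1}$. This is the geometric form of the Magnus embedding, see~\cite{MRUV}. We write $[g]$ for the flow in $\mathcal C_k$ of $g\in\Gamma_{k+1}$. Then $[gh]=[g]+g[h]$.

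\begin{lemma}\label{lem:support}
Let $\theta\colon\Gamma_{k+1}\to\Gamma'_{k+1}$ be an isomorphism. The support of $[\theta g]$ and the $\theta$--image of the support of $[g]$ are at Hausdorff distance bounded independently of $g\neq1$.
\end{lemma}

\begin{proof}
We obtain $[\theta g]$ from $[g]$ by replacing each edge $h[x_i]$ with $\theta(h)[\theta x_i]$. Hence the first set lies in a bounded neighborhood of the second. For the converse, apply this to $\theta^{-1}$, and use that $\theta\colon\Gamma_k\to\Gamma_k'$ is bi-Lipschitz.
\end{proof}

\section{Simple words and simple lines}\label{sec:simple}

Let $\Sigma$ be a compact connected oriented hyperbolic surface with non-empty geodesic boundary and a base point on the boundary. Choose disjoint geodesic arcs $a_1,\dots,a_r$ that cut it into a disk. The dual simple loops form a basis of $F=\pi_1\Sigma$. Let $\Sigma_k$ be the cover with deck group $\Gamma_k$. The graph dual to the lifted arcs is $\mathcal C_k$.

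The following is well known, see~\cite{MP} for instance.

\begin{lemma}\label{lem:scc}
A simple closed curve that is not null-homotopic does not lie in $F^{(2)}$.
\end{lemma}

\begin{proof}
We may assume that it is null-homologous. Then it bounds a subsurface of positive genus. Its class in the second lower central quotient $\bigwedge^2H_1(\Sigma)$ is the bivector dual to the intersection form of that subsurface, and this is not zero.
\end{proof}

\begin{definition}
A word is {\em simple} if it is reduced and records the crossings of an embedded arc in the interior of $\Sigma$ with the arcs $a_i$.
\end{definition}

Subwords and inverses of simple words are simple. Everything else in this paper rests on the next result.

\begin{theorem}\label{thm:simple}
A non-empty simple word is non-trivial in $\Gamma_4$.
\end{theorem}

\begin{proof}
Let $J\subset\Sigma_2$ be a lift of an embedded arc that reads the word. Its $\Gamma_2$--translates are pairwise disjoint. Fix a left-invariant order on $\Gamma_2$, and let $a$ be a lift of one of the arcs that are crossed. Only finitely many translates of $J$ meet $a$. After translating $a$, we can assume that
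\begin{equation}\label{eq:max}
J\cap a\neq\emptyset\qquad\text{and}\qquad gJ\cap a=\emptyset\quad\text{for all }g>1.
\end{equation}
Given distinct points $p,q\in J\cap a$, let $I$ be the subarc of $J$ between them, and close it up along $a$ to a loop $c$. We claim that $c$ is not null-homologous in $\Sigma_2$. It then follows that a lift of $J$ to $\Sigma_3$ meets every lift of $a$ at most once. So the flow of the word in $\mathcal C_3$ has a coefficient $\pm1$, which proves the theorem.

Suppose that $c$ bounds a $2$--chain. The multiplicity $m$ of that chain is a locally constant function on $\Sigma_2\setminus c$. It vanishes on $\partial\Sigma_2$ and outside a compact set, and it jumps by $\pm1$ across $I\setminus a$.

Let $\bar I$ and $\bar a$ denote the images in $\Sigma$. Take a close parallel copy $\bar b$ of $\bar a$, on the side into which $I$ leaves $p$, so that $\bar b$ crosses $\bar I$. Two crossings that are consecutive along $\bar b$ determine a simple closed curve in $\bar I\cup\bar b$. It is not null-homotopic, because the word is reduced. By Lemma~\ref{lem:scc}, consecutive crossings along a lift $b$ of $\bar b$ therefore lie on different translates of $I$. Translate $b$ so that the least $g$ with $gI\cap b\neq\emptyset$ is $g=1$, and pick $e\in I\cap b$.

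Follow $b$ from $e$, in either direction, up to the first point on $\partial\Sigma_2$ or on a translate of $I$. Call this open segment $\delta$. No translate of $\delta$ meets $c$. If $\delta$ ends on the boundary, then $m=0$ on $\delta$. Otherwise it ends on $gI$ for some $g>1$. In that case the set
\[
\delta\cup gI\cup g\delta\cup g^2I\cup g^2\delta\cup\cdots
\]
is connected and unbounded, and it misses $c$ by~\eqref{eq:max}. Again $m=0$ on $\delta$. So $m$ vanishes on both sides of $I$ at $e$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:geodesic}
For $k\geq4$, the path of a simple word in $\mathcal C_k$ is embedded. For $k\geq5$, it is the unique geodesic between its endpoints. In particular, two such paths then have connected or empty intersection.
\end{corollary}

\begin{proof}
For the first claim, apply the theorem to all subwords. A word with the same image in $\Gamma_5$ has the same flow in $\mathcal C_4$. It must traverse all edges of this embedded path, so it is either longer or the same word.
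\end{proof}

A geodesic segment or complete geodesic in $\Sigma_k$ is a {\em simple segment} or a {\em simple line} if its image in $\Sigma$ has no transverse self-intersection. Lifts of simple closed geodesics and of boundary curves are included. The finite words read along it are simple, because a closed geodesic can be perturbed to an embedded spiral. For $k\geq5$, simple segments and lines are thus quasi-geodesics with uniform constants. We identify them with their paths in $\mathcal C_k$ when convenient.

\begin{proposition}\label{prop:unique}
For $k\geq5$, two simple lines in $\Sigma_k$ at finite Hausdorff distance are equal.
\end{proposition}

\begin{proof}
Let $(g_i)$ and $(h_i)$ be their vertices. Both are geodesics in $\mathcal C_k$. After reversing one if necessary, the elements $b_i=g_i^{-1}h_i$ therefore lie in a finite set. In $\mathcal C_{k-1}$ we have
\[
[h_i]-[g_i]=g_i[b_i].
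\]
The $g_i$ are distinct in $\Gamma_{k-1}$, so this tends to zero edge by edge as $i\to\pm\infty$. Hence the two lines have the same flow in $\mathcal C_{k-1}$. They are embedded there, so they become the same edge path after a shift of the index. After this shift, the difference $[h_i]-[g_i]$ is independent of $i$ and still tends to zero. So it vanishes, and $h_i=g_i$ in $\Gamma_k$. The edge path determines the line.
\end{proof}

\section{Partners}\label{sec:partners}

Let $f$ be an orientation-preserving mapping class of $\Sigma$, with isotopies free on the boundary. Its mapping torus $M$ has fundamental group $G=F\rtimes\bbZ$. We call the projection to $\bbZ$ the {\em degree}. The group $G_k=G/F^{(k)}$ acts on $\Sigma_k$ by lifts of the powers of $f$, and on the simple lines by straightening.

We recall what we need from Nielsen--Thurston theory~\cite{BLM,CB}. Let $C$ be the canonical reduction system of $f$, realized by geodesics. It cuts $\Sigma$ into {\em pieces}, on each of which the return map is periodic or pseudo-Anosov. The lifts of the curves in $C\cup\partial\Sigma$ to a cover are its {\em walls}, and they cut the cover into pieces as well. The two sides of an interior wall of $\Sigma_k$ belong to different pieces, because loops in $\Sigma_k$ are null-homologous in $\Sigma$. A piece of $\Sigma_k$ is determined by its set of boundary walls, because $\Sigma_k$ is connected and has boundary.

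The $G_k$--orbits of walls and pieces correspond to the tori, including boundary tori, and the pieces of the JSJ decomposition of $M$. The stabilizers are the images of their fundamental groups. The groups of the tori inject into $G_k$ for $k\geq2$, by Lemma~\ref{lem:scc}. A periodic piece corresponds to a Seifert fibered space. Its regular {\em fiber}, oriented to have positive degree, fixes all lines in the piece. Adjacent periodic pieces have independent fibers. Equivalently, a power of $f$ twists non-trivially along the curve between them.

A pseudo-Anosov piece $Y$ contains two minimal measured geodesic laminations $\Lambda^\pm$ without closed leaves. The return map multiplies the $\Lambda^\pm$--measure of arcs by $\rho^{\mp1}$ for some $\rho>1$. Their complementary regions in $Y$ are ideal polygons and one crown at each boundary curve. The only periodic conjugacy classes in $\pi_1Y$ are the powers of the boundary curves. We represent $f$ by a homeomorphism that preserves $C$ and these laminations.

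Now let $f'$ be a mapping class of a second surface $\Sigma'$. From here until Proposition~\ref{prop:walls}, we fix $k\geq5$ and a degree-preserving isomorphism
\[
\theta\colon G_{k+1}\longrightarrow G'_{k+1}.
\]
We also write $\theta$ for the maps that it induces. Lifting it to a homomorphism $F\to F'$ gives a map $\Sigma\to\Sigma'$ with a $\Gamma_k$--equivariant lift $\tau\colon\Sigma_k\to\Sigma_k'$. This is a quasi-isometry. For $g\in G_k$, the maps $\tau g$ and $\theta(g)\tau$ are at bounded distance, by equivariance and compactness.

\begin{definition}
A simple line $\ell'$ in $\Sigma'_k$ is the {\em partner} of a simple line $\ell$ in $\Sigma_k$ if it is at finite Hausdorff distance from $\tau\ell$.
\end{definition}

By Proposition~\ref{prop:unique}, this defines a partial bijection, and it is $G_k$--equivariant. To find partners, choose elements $t\in G$ and $t'\in G'$ of the same degree $N>0$ that act on $F$ and $F'$ as homeomorphisms fixing the base points. Write $\theta(t)=vt'$ with $v\in F'$. Let $B$ be a geodesic multicurve that is invariant under $f'^N$. Given a basis element $x$ of $F$, let $\gamma_n\subset\Sigma_k$ be the based lift of the geodesic loop $t^nxt^{-n}$. It is a simple segment.

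\begin{lemma}\label{lem:cover}
There is a constant $D$ such that $\gamma_n$ is a union of $O(n^2)$ segments $\sigma$ with the following property: $\tau\sigma$ is within Hausdorff distance $D$ of a simple segment that does not cross the lifts of $B$. If $v=1$, then $O(1)$ segments suffice.
\end{lemma}

\begin{proof}
Let $y\in F'$ lift $\theta(x)$, and put $g=t^nxt^{-n}$. Then
\[
\theta(g)=v_n\,(t'^nyt'^{-n})\,v_n^{-1},\qquad v_n=\prod_{j=0}^{n-1}t'^jvt'^{-j}.
\]
This is a product of $s\leq2n|v|+|y|$ elements of the form $t'^jx_i'^{\pm1}t'^{-j}$. Each is a simple geodesic loop that crosses $B$ at most $\beta$ times, with $\beta$ independent of $j$. So $[\theta g]$ is the sum of $s$ simple paths in $\mathcal C'_k$, any two of which have connected or empty intersection. Subdivide them at the ends of these intersections and at the crossings with $B$. The coefficient of $[\theta g]$ is constant along each of the resulting subpaths. Its support is thus a union of at most $s(2s+\beta)$ subpaths. Up to bounded error, they are simple segments $\sigma'$ that do not cross $B$.

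The support of $[g]$ is all of $\gamma_n$. By Lemma~\ref{lem:support}, the union of the $\sigma'$ is at Hausdorff distance at most some $D_0$ from $\tau\gamma_n$. For each $\sigma'$, let $\sigma$ be the smallest subsegment of $\gamma_n$ that contains all points whose image is within $D_0$ of $\sigma'$. These subsegments cover $\gamma_n$. Since $\sigma'$ is connected and $\tau\gamma_n$ is a uniform quasi-geodesic, the points in question leave only bounded gaps in $\sigma$. This gives $D$.
\end{proof}

We use the lemma as follows. Choose one such segment for each $n$, with a point on it whose distance from both ends tends to infinity. Translate these points into a compact set and pass to a subsequence. All segments involved are uniform quasi-geodesics. So the limit is a simple line with a partner at distance at most $D$ that does not cross $B$. For the same reason, the set of lines with such a partner is closed.

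\begin{proposition}\label{prop:leaves}
Let $\Lambda^+$ belong to a pseudo-Anosov piece $Y$. Every lift of a leaf of $\Lambda^+$ to $\Sigma_k$ has a partner, at distance at most $D$, that does not cross any wall.
\end{proposition}

\begin{proof}
Take $B=C'$, choose $N$ so that $f^N$ preserves $Y$, and let $x$ be a basis element that crosses $\Lambda^-$. The $\Lambda^-$--measure of $\gamma_n$ grows exponentially. Hence the measure of one of the $O(n^2)$ segments tends to infinity. Center that segment at a point of $\Lambda^-$ that divides its measure in half, and let $\ell$ be a limit.

The $\Lambda^+$--measure of $\gamma_n$ tends to zero, so $\ell$ does not cross $\Lambda^+$. It passes through the interior of $Y$. Therefore it is a leaf of $\Lambda^+$, or at least one of its ends runs into a spike of a polygon or crown. By minimality, every leaf of $\Lambda^+$ is a limit of translates of $\ell$.
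\end{proof}

\section{Pseudo-Anosov pieces}\label{sec:pA}

\begin{theorem}\label{thm:piece}
Let $Y_k$ be a pseudo-Anosov piece of $\Sigma_k$. There is a pseudo-Anosov piece $Y_k'$ of $\Sigma'_k$ such that passing to partners is a bijection between their boundary walls. Moreover, $\theta$ restricts to an isomorphism between their stabilizers in $G_k$ and $G'_k$. This isomorphism and this bijection are induced by a homeomorphism between the corresponding JSJ pieces.
\end{theorem}

\begin{proof}
Let $Y$ be the piece below $Y_k$, and write $\Lambda=\Lambda^+$.

{\em Step 1: a map on the lamination.} For $z\in\Sigma_k$ over $\Lambda$, let $p(z)$ be the partner of the leaf through $z$. Identify $p(z)$ with $\mathbb R$ by arc length, and let $H(z)\in p(z)$ be the center of mass of the density
\[
y\longmapsto\max\{0,\,D+1-d(y,\tau z)\}.
\]
If $z_i\to z$, then every limit of the lines $p(z_i)$ is a partner of the leaf through $z$, and so equals $p(z)$. The densities are supported in intervals of bounded length. Hence $H$ is continuous. It is equivariant and descends to a map $H\colon\Lambda\to\Sigma'$.

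No $p(z)$ covers a closed geodesic. Otherwise it would be invariant under a non-trivial element of $\Gamma_k'$, and the leaf would be closed by equivariance. So the lines $p(z)$ are disjoint from the walls, and the connected set $H(\Lambda)$ lies in a single piece $Y'$.

{\em Step 2: extension.} Remove one point from each complementary polygon of $\Lambda$ to get $Y^\circ\subset Y$. We can assume that the return map $f^j$ permutes these points. By removing large disks from the polygons and large collars from the crowns, we see that $\Lambda$ has a basis of neighborhoods that are deformation retracts of $Y^\circ$. Maps and homotopies into a surface extend from $\Lambda$ to a neighborhood. Hence $H$ extends to a map $h\colon Y^\circ\to Y'$, and two maps $Y^\circ\to Y'$ are homotopic as soon as they are homotopic on $\Lambda$.

Equivariant lifts of $h$ are sections of a covering space of $Y^\circ$. So the given lift over $\Lambda$ extends to a neighborhood, and then to a $\theta$--equivariant lift $h_k$ of $h$. Let $Y'_k$ be the piece into which it maps the part of $Y_k$ over $Y^\circ$.

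Let $g\in G_k$ have degree $j$ and stabilize $Y_k$. The curve $\theta(g)p(z)$ straightens to $p(gz)$. Join $\theta(g)H(z)$ to this straightening by the perpendicular, taken in the universal cover, and continue along $p(gz)$ to $H(gz)$. These paths stay in a piece over $Y'$, and they depend continuously and equivariantly on $z$. They give a homotopy $f'^jH\simeq Hf^j$ on $\Lambda$, so that
\begin{equation}\label{eq:commute}
f'^jh\simeq hf^j\colon Y^\circ\longrightarrow Y'.
\end{equation}

The piece $Y'$ is pseudo-Anosov. To see this, take a non-peripheral simple closed geodesic $y$ in $Y$. If $Y'$ were periodic, then~\eqref{eq:commute} would make infinitely many of the curves $f^{jn}(y)$ conjugate in $\Gamma_k$. By Corollary~\ref{cor:geodesic}, their stable word lengths in $\Gamma_k$ equal their cyclic word lengths in $F$. These tend to infinity, a contradiction.

{\em Step 3: the map is a homeomorphism up to homotopy.} By~\eqref{eq:commute}, the map $h$ sends the peripheral loops of $Y^\circ$ to periodic classes, that is, to powers of boundary curves of $Y'$. The loops around the removed points go into $F'^{(k)}$. Their images are therefore trivial, by Lemma~\ref{lem:scc} and since $\Gamma_k'$ is torsion-free. The boundary curves of $Y$ are non-trivial in $\Gamma_k$ and have non-trivial images. After a homotopy, we thus have a map of pairs $h\colon(Y,\partial Y)\to(Y',\partial Y')$.

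Its lift $h_k\colon Y_k\to Y'_k$ is at bounded distance from $\tau$, hence proper. It maps each boundary wall to its partner, with degree $\pm1$ by equivariance. Distinct walls have distinct partners. It follows that $h_k$ has degree $\pm1$, and then that every boundary wall of $Y'_k$ is hit. This is the claimed bijection. Pieces are determined by their boundary walls, so $\theta$ identifies the two stabilizers.

Consequently, $h$ has degree $\pm1$ as well, and $h_*\colon\pi_1Y\to\pi_1Y'$ is onto. The same argument for $\theta^{-1}$ and $Y_k'$ gives a surjection in the other direction. Free groups of finite rank are Hopfian, so $h_*$ is bijective. By Nielsen's theorem~\cite[Thm.~13.1]{Hempel}, we can take $h$ to be a homeomorphism.

{\em Step 4: mapping tori.} Lift $g$ and $\theta(g)$ to elements $\hat g$ and $\hat g'$ in the groups of the two JSJ pieces. Both have the least positive degree there. By~\eqref{eq:commute}, the map $h$ extends to a homeomorphism of these pieces. It sends $\hat g$ to $u\hat g'$ for some $u\in\pi_1Y'$. Since $h_*$ lifts $\theta$, the image $\bar u\in\Gamma'_k$ centralizes the image of $\pi_1Y'$. So $\bar u$ moves each lift in $Y_k'$ of a simple closed geodesic by a bounded amount, and it preserves that lift by Proposition~\ref{prop:unique}. If $\bar u\neq1$, all these lifts would be at finite Hausdorff distance from each other, against the same proposition. Hence $\bar u=1$, and the homeomorphism induces $\theta$.
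\end{proof}

\begin{corollary}\label{cor:pA}
Let $f$ be pseudo-Anosov, let $f'$ be arbitrary, and let $k\geq5$. Suppose that an isomorphism $\theta\colon\Gamma_{k+1}\to\Gamma'_{k+1}$ conjugates the outer action of $f$ to that of $f'$. Then there is a homeomorphism $\Sigma\to\Sigma'$ that conjugates $f$ to $f'$ and induces $\theta$ on $\Gamma_k$.
\end{corollary}

\begin{proof}
The assumption allows us to extend $\theta$ to $G_{k+1}\to G'_{k+1}$. Apply the theorem to $Y_k=\Sigma_k$. Then $Y_k'$ is stabilized by all of $\Gamma'_k$, so that $H_1(Y')\to H_1(\Sigma')$ is onto. This forces $C'$ to be empty.
\end{proof}

\section{Periodic pieces}\label{sec:periodic}

There is no exponential growth in a periodic piece. We will recognize these pieces from their walls instead.

\begin{proposition}\label{prop:walls}
Suppose that $t$ and $t'$ can be chosen with $\theta(t)=t'$. Then every interior wall of $\Sigma_k$ has a partner, and this partner is a wall.
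\end{proposition}

\begin{proof}
By Theorem~\ref{thm:piece}, we can assume that the wall covers a curve $c$ with periodic pieces on both sides. Replace $t$ and $t'$ by powers so that $f^N$ and $f'^N$ preserve all pieces and are isotopic to the identity on the periodic ones. Let $B$ be empty or any $f'$--periodic simple closed geodesic.

Choose a basis element $x$ that crosses $c$. In the universal cover it meets three successive walls $w_1,\tilde c,w_2$. A suitable lift of $f^{Nn}$ fixes $w_1$ and $\tilde c$ and sends $w_2$ to $c^{en}w_2$, where $e\neq0$ is the amount of twisting. So $\gamma_n$ follows a lift of $c$ within distance $1$ along a length that tends to infinity. The same holds for one of the $O(1)$ segments in Lemma~\ref{lem:cover}. In the limit, the lifts of $c$ have partners that do not cross $B$. By uniqueness, these do not depend on $B$.

By equivariance, the partners cover a closed $f'$--periodic geodesic $c'$. We have seen that it crosses no periodic simple closed geodesic. This property characterizes the curves of $C'\cup\partial\Sigma'$ among the periodic ones.
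\end{proof}

The next result concerns a single mapping class.

\begin{proposition}\label{prop:fixed}
Let $k\geq5$, and let $g\in G_{k+1}$ have positive degree. Suppose that $g$ fixes two walls of $\Sigma_{k+1}$ with distinct images $w_1$ and $w_2$ in $\Sigma_k$. Then $w_1$ and $w_2$ are boundary walls of one periodic piece, whose fiber has a non-trivial power in common with $g$ in $G_k$.
\end{proposition}

\begin{proof}
Pass to a power of $g$ that preserves the orientations of the two walls, and such that the underlying power of $f$ preserves all pieces and is isotopic to the identity on the periodic ones. Take a path in $\Sigma_{k+1}$ that comes in from infinity along the first wall, goes over to the second, and leaves along it. Its image defines a class $z$ in the locally finite homology of $\Sigma_k$, that is, a locally finite cycle in $\mathcal C_k$. Up to proper homotopy, $g$ changes the path by a closed loop in $\Sigma_{k+1}$. Such loops are null-homologous in $\Sigma_k$, so $gz=z$.

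We can write $z$ as a finite sum of oriented simple lines $\ell_i$, each contained in a piece and asymptotic to walls at both ends. Indeed, cut the path at the walls, and decompose each part into boundary paths and lifts of embedded essential arcs. Spin the ends of these arcs along the oriented boundary of their piece to obtain simple lines. What remains is a cycle in finitely many walls, hence a sum of walls.

Choose a subsequence along which each $g^n\ell_i$ converges or leaves every compact set. These are geodesics in $\mathcal C_k$, so their flows converge edge by edge. Thus $z$ is the sum of the limit lines, and each of these is of one of three types:
\begin{enumerate}
\item[(i)] a wall;
\item[(ii)] a line in a pseudo-Anosov piece that does not cross $\Lambda^+$;
\item[(iii)] a line in the interior of a periodic piece, asymptotic to walls at both ends, and fixed by a power of $g$.
\end{enumerate}
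In a pseudo-Anosov piece, this holds because $\ell_i$ has finite $\Lambda^+$--measure, which $g$ contracts. In a periodic piece, all $g^n\ell_i$ cover the same geodesic of $\Sigma$, which accumulates only on the boundary of the piece. So they converge to a wall or are eventually constant along the subsequence.

By Corollary~\ref{cor:geodesic}, two ends of simple lines either eventually coincide in $\mathcal C_k$ or are eventually disjoint. Form a finite graph with the classes of ends as vertices and the limit lines as edges. Comparing coefficients far out, we find that the sum of the edges has as its boundary an end of $w_2$ minus an end of $w_1$. So there is a chain of limit lines from $w_1$ to $w_2$ in which successive lines share an end. It lifts to a chain of successively asymptotic lines in the universal cover.

For a wall $w$ there, let $V(w)$ consist of its two endpoints and of the ideal vertices of the $\Lambda^+$--crowns along $w$, if any. These sets are pairwise disjoint. A line of type (i) or (ii) with one endpoint in $V(w)$ is $w$ itself or lies in the closure of such a crown. So its other endpoint is in $V(w)$, too. The chain can therefore pass from one set $V(w)$ to another only along lines of type (iii). Hence $w_1$ and $w_2$ are connected in $\Sigma_k$ by a sequence of periodic pieces, each containing a line of type (iii) and sharing a wall with the next.

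The stabilizer of a line of type (iii) meets $\Gamma_k$ trivially, so it is cyclic. It contains the fiber and a power of $g$. Thus every fiber in the sequence has a power in common with $g$. Adjacent periodic pieces have independent fibers, so all pieces in the sequence are equal.
\end{proof}

\section{Fibered knots}\label{sec:knots}

Let $K$ be a non-trivial fibered knot with fiber surface $\Sigma$. Then $M$ is the knot exterior and $F=G^{(1)}$, so that $G_k=G/G^{(k+1)}$. The unknot is the only fibered knot with $G^{(1)}=G^{(2)}$, and we disregard it from now on.

\begin{theorem}\label{thm:hyp}
Let $K$ be a hyperbolic fibered knot and $K'$ a fibered knot. For $n\geq7$, every isomorphism $G/G^{(n)}\to G'/G'^{(n)}$ is induced, modulo $G^{(n-1)}$, by a homeomorphism of the exteriors. In particular, $K$ and $K'$ agree up to orientation and mirror image.
\end{theorem}

\begin{proof}
The monodromy of $K$ is pseudo-Anosov. After replacing $f'$ by its inverse if necessary, the isomorphism preserves degrees. Apply Theorem~\ref{thm:piece} with $k=n-2$ and $Y_k=\Sigma_k$. As in Corollary~\ref{cor:pA}, we get $Y'=\Sigma'$. The last claim follows from the theorem of Gordon and Luecke~\cite{GL}.
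\end{proof}

\begin{corollary}\label{cor:beck}
Let $K$ be a hyperbolic fibered knot and $K'$ a fibered knot. If the quandles $X_6K$ and $X_6K'$ are isomorphic, then so are $\rmQ K$ and $\rmQ K'$.
\end{corollary}

\begin{proof}
Regard groups as quandles under conjugation. We claim that $\rmQ K\to G/G^{(j+1)}$ factors through $X_jK$. This is clear for $j=0$. Assume it for $j$, and put $\bar G=G/G^{(j+1)}$ and $A=\bbZ\bar G\otimes_{\bbZ G}\mathrm IG$, where $\mathrm IG$ is the augmentation ideal. The Magnus homomorphism $G\to A\rtimes\bar G$, given by $g\mapsto(1\otimes(g-1),\bar g)$, has kernel $G^{(j+2)}$. The pullback of $A\rtimes\bar G\to\bar G$ to $X_jK$ is a Beck module that receives a morphism from $\rmQ K$ over $X_jK$. This morphism factors through the universal derivation, which proves the claim for $j+1$.

It follows that the group associated with $X_6K$ is a quotient of $G$ by a subgroup of $G^{(7)}$. So we get an isomorphism $G/G^{(7)}\cong G'/G'^{(7)}$ that preserves degrees. The homeomorphism from Theorem~\ref{thm:hyp} then preserves the oriented meridian~\cite{GL}, and so it identifies the knot quandles.
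\end{proof}

We now come to the main result. Let $\mu$ and $\lambda$ denote the meridian and the longitude of an oriented knot.

\begin{theorem}\label{thm:main}
Two oriented fibered knots $K$ and $K'$ are isotopic if and only if there is an isomorphism $\theta\colon G/G^{(8)}\to G'/G'^{(8)}$ with $\theta(\mu)=\mu'$ and $\theta(\lambda)=\lambda'$.
\end{theorem}

\begin{proof}
The condition is clearly necessary. Given $\theta\colon G_7\to G_7'$, the preceding sections apply with $k=6$ and with $k=5$, and we can take $t=\mu$ and $t'=\mu'$.

{\em The decomposition.} The walls in $\partial\Sigma_6$ have partners in $\partial\Sigma_6'$, because $\theta(\lambda)=\lambda'$. By Proposition~\ref{prop:walls} and symmetry, passing to partners is a bijection between all walls of $\Sigma_6$ and of $\Sigma_6'$. It covers the corresponding bijection for $\Sigma_5$ and $\Sigma'_5$. We claim that the latter matches the pieces. For pseudo-Anosov pieces, this is Theorem~\ref{thm:piece}.

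Let $Z$ be a periodic piece of $\Sigma_5$ with fiber $h$. It has at least two boundary walls: if the piece below it has only one boundary curve, then it has positive genus, and the stabilizer of $Z$ in $\Gamma_5$ is not cyclic. The fiber of a piece of $\Sigma_6$ above $Z$ fixes all boundary walls of that piece, so its image under $\theta$ fixes their partners. By Proposition~\ref{prop:fixed}, the partners of any two boundary walls of $Z$ lie on a periodic piece whose fiber has a power in common with $\theta(h)$. A wall lies on at most one such piece, so a single piece $Z'$ works for all of them. By symmetry, it has no other boundary walls. Its fiber is $\theta(h)$, since both elements are primitive and of positive degree in the stabilizer of a wall.

Passing to orbits, we get bijections $T\mapsto T'$ on the tori and $P\mapsto P'$ on the pieces of the JSJ decompositions. They preserve incidence and the boundary torus. We also get isomorphisms $\theta_T\colon\pi_1T\to\pi_1T'$. These do not depend on the choice of a wall over $T$, by equivariance. They preserve Seifert fibers, and on the boundary of a hyperbolic piece they are induced by a homeomorphism $P\to P'$. It remains to find such homeomorphisms for the Seifert pieces.

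{\em Longitudes.} Each torus $T$ bounds a non-trivial knot exterior in $M$. The fibration restricts to it, and a component of a fiber is a subsurface $\Sigma_T\subset\Sigma$ with one boundary curve. Let $\lambda_T=\partial\Sigma_T$ be its longitude, and let $\mu_T$ be its meridian of positive degree. Since $\theta$ preserves degrees, we have
\[
\theta_T(\lambda_T)=\lambda_{T'}^{\pm1}\qquad\text{and}\qquad\theta_T(\mu_T)=\mu_{T'}\lambda_{T'}^{j(T)}
\]
for some integer $j(T)$. Choose $\Sigma_T$ and $\Sigma_{T'}$ below a pair of partner walls. The class of $\lambda_T$ in $\bigwedge^2H_1(\Sigma)$ is the bivector $\omega_T$ dual to the intersection form on $H_1(\Sigma_T)$. In particular, $\theta(\lambda)=\lambda'$ implies that $\theta$ preserves the intersection form on $H_1(\Sigma)$. The smallest summand that carries $\omega_T$ is $H_1(\Sigma_T)$. So $\theta(\omega_T)=\pm\omega_{T'}$ implies that $\theta$ maps $H_1(\Sigma_T)$ isometrically onto $H_1(\Sigma_{T'})$. Hence the sign is positive, and the two subsurfaces have the same genus.

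{\em Meridians.} We prove $j(T)=0$ by induction along the JSJ tree, starting from $\partial M$, where it holds by assumption. Let $P$ be a piece with boundary tori $T_0,\dots,T_s$, where $T_0$ is the one towards $\partial M$, and suppose $j(T_0)=0$. Write $\mu_i$ and $\lambda_i$ for the classes on $T_i$. We use the standard description of the pieces of a knot exterior~\cite{Budney}.

The group $H_1(P)$ has the basis $\mu_0,\lambda_1,\dots,\lambda_s$, and each $\mu_i$ is homologous to a multiple of $\mu_0$. If $P$ is hyperbolic, the homeomorphism $P\to P'$ therefore gives $j(T_i)=0$ for all $i$.

If $P$ is Seifert fibered with fiber $h$, there are three cases, which are distinguished by $s$.
\begin{itemize}
\item If $s\geq2$, then $P$ is a composing space, and $h=\mu_0=\dots=\mu_s$. Since fibers are preserved, $j(T_i)=0$.
\item If $s=1$, then $P$ is a $(p,q)$--cable space, with $p=\deg\mu_1/\deg\mu_0\geq2$ and $h^{\pm1}=\mu_0^{pq}\lambda_0=\mu_1^q\lambda_1^p$. So $P'$ has the same $p$ and $pq$, hence the same $q$. As $q\neq0$, we get $j(T_1)=0$.
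\item If $s=0$, then $P$ is the exterior of a $(p,q)$--torus knot, with $h^{\pm1}=\mu_0^{pq}\lambda_0$. The number $pq$ and the genus $(|p|-1)(|q|-1)/2$ are the same for $P'$, and they determine the torus knot.
\end{itemize}
In each case, $P$ and $P'$ are copies of the same standard model. In a composing space, every permutation of $T_1,\dots,T_s$ is realized by a homeomorphism that respects meridians and longitudes. So there is a homeomorphism $P\to P'$ that preserves all $\mu_i$ and $\lambda_i$, and hence induces the maps $\theta_{T_i}$.

The homeomorphisms of the pieces agree up to isotopy on the tori, and we can glue them to a homeomorphism $M\to M'$. It preserves $\mu$ and $\lambda$. So it extends to an orientation-preserving homeomorphism of the $3$--sphere that takes $K$ to $K'$ as oriented knots.
\end{proof}

\begin{remark}
We do not claim that the numbers $7$ and $8$ are optimal. The longitude lies in $G^{(2)}$, so the metabelian quotient cannot separate the two trefoils. The least depth for which Theorem~\ref{thm:main} holds thus lies between $3$ and $8$.
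\end{remark}

\begin{example}
Both knots have to be fibered. Let $J$ be a non-trivial knot with trivial Alexander polynomial, such as the Conway knot. The commutator subgroup of its group is perfect, so it dies in every solvable quotient of the group of $K\#J$. Therefore $K$ and $K\#J$ have the same solvable quotients, with the same meridian and longitude, at every depth.
\end{example}

\end{document}
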